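\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Main}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\cQ{\mathcal Q}
\def\cZ{\mathcal Z}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\Leb{\operatorname{Leb}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Almost Lebesgue spectrum that survives inducing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Kakutani class of zero entropy in which the product of any two members has a Lebesgue component of infinite multiplicity. Every member has a function whose correlations are square summable up to an arbitrarily small prescribed loss.
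\end{abstract}

\maketitle

\section{Introduction}

A dynamical system $(T,X,\mu)$ is here an invertible measure preserving transformation of a standard non-atomic probability space. A set $A\subset X$ of positive measure gives the induced system $(T_A,A,\mu_A)$, where $T_A$ is the first return map and $\mu_A$ is the normalized restriction of $\mu$. Two ergodic systems are \emph{Kakutani equivalent} if they induce isomorphic systems. In particular, all the $T_A$ belong to the class of an ergodic $T$.

We write $U_Tf=f\circ T$. The correlations $\rho_f(n)=\langle U_T^nf,f\rangle$ are the Fourier coefficients of the spectral measure $\sigma_f$ on $\T=\R/\Z$, and $\sigma_T$ denotes the maximal spectral type of $U_T$ on the space $L^2_0$ of functions of mean zero. We say that $T$ has a \emph{Lebesgue component of infinite multiplicity} if $U_T$ contains infinitely many orthogonal copies of the bilateral shift.

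De la Rue \cite{dlRa} proved that every ergodic system induces one with Lebesgue maximal spectral type. Abdedou, Fayad and Thouvenot \cite{AFT} showed that the multiplicity can be made infinite. Inducing can therefore always create Lebesgue spectrum, and the converse question is whether it can remove it. In positive entropy it cannot, by Abramov's formula and the Rokhlin--Sinai theorem (see \cite{KL}). The class of the irrational rotations, on the other hand, contains systems with discrete spectrum. There are many other classes of zero entropy \cite{Fe,ORW}, and one would like to know if entropy is the only thing that can force a large spectrum on a whole class. We show that it is not.

\begin{Main}\label{main.product}
There is a mixing system $T$ of zero entropy such that $S\times S'$ has a Lebesgue component of infinite multiplicity whenever $S$ and $S'$ are Kakutani equivalent to $T$. In particular this holds for $T_A\times T_B$, for all sets $A,B$ of positive measure.
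\end{Main}

This follows from a statement about the individual members of the class.

\begin{Main}\label{main.almost}
Let $\Omega:\N\to[1,\infty)$ be nondecreasing and unbounded. There is a mixing Gaussian system $T$ of zero entropy with the following property. For every $(S,Y,\nu)$ Kakutani equivalent to $T$ and every $\eta>0$, there is $f\in L^2_0(Y,\nu)$ of norm $1$ such that
\begin{equation}\label{eq.main}
\sum_{n\in F}|\rho_f(n)|^2\le \eta\,\Omega(|F|)\qquad\text{for every finite nonempty }F\subset\Z\setminus\{0\}.
\end{equation}
\end{Main}

For $\Omega(K)=1+\log K$, the correlations of $f$ lie in $\ell^p$ for all $p>2$. For $\Omega\equiv1$, the conclusion would say exactly that $\Leb\ll\sigma_S$. We do not reach this endpoint, so we do not decide whether every zero entropy system induces one with singular spectrum, or with simple spectrum. We can, however, exclude any fixed spectral type that misses a part of Lebesgue measure. This gives a converse to the theorem of de la Rue.

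\begin{Main}\label{main.least}
Let $\sigma$ be a finite measure on $\T$ that does not dominate Lebesgue measure. There is a Kakutani class of zero entropy in which no system $S$ satisfies $\sigma_S\ll\sigma$. Hence the Lebesgue type is the least maximal spectral type that can be induced from every ergodic system of zero entropy.
\end{Main}

The method also gives a sharp bound at lower dimensions. Let $\dim\sigma$ be the infimum of the Hausdorff dimensions of the Borel sets that carry $\sigma$, and let $G_\tau$ be the Gaussian system of a symmetric continuous probability measure $\tau$.

\begin{Main}\label{main.dim}
If $S$ is Kakutani equivalent to $G_\tau$, then $\dim\sigma_S\ge\dim\tau$. For every $\alpha\in[0,1]$ there is a Kakutani class of zero entropy on which the minimum of $\dim\sigma_S$ is $\alpha$.
\end{Main}

The closest earlier result that we know of is due to de la Rue \cite{dlRb}. Using a Gaussian--Kronecker system that is not loosely Bernoulli, he found a measure that is not a spectral measure of any system induced by a rotation. That theorem excludes a measure from a class, whereas ours force spectrum on every member of a class. The known numerical invariants of Kakutani equivalence, such as Ratner's \cite{Ra}, count orbits and are not defined spectrally. It is classical that singular measures can have almost square summable Fourier coefficients \cite{WW}, and that a Gaussian system of zero entropy can have a Lebesgue component \cite{NP}. What has to be proved here is persistence under every measurable time change.

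\section{Notation and Preliminaries}

We put $e(\theta)=e^{2\pi i\theta}$. For a measure $\sigma$ on $\T$ we write
$$\rho_\sigma(n)=\int e(n\theta)\,d\sigma(\theta),\qquad b(\sigma)=\sup_{n\ne0}|\rho_\sigma(n)|.$$
The \emph{frequencies} of a trigonometric polynomial $g=\sum\hat g(n)e(n\theta)$ are the $n$ with $\hat g(n)\neq0$, and $\|g\|_2$ is its norm in $L^2(\Leb)$. Intervals of times are intervals of integers. The Shannon entropy $H$ is taken with natural logarithms.

\subsection{Gaussian processes}

Let $\tau$ be a symmetric continuous probability measure on $\T$. A \emph{$\tau$-process} is a real centered Gaussian process $w=(w_s)_{s\in\Z}$ with $\E\,w_sw_{s'}=\rho_\tau(s-s')$, and $G_\tau$ is the shift on $\R^\Z$ with the law of $w$. This system is ergodic, its maximal spectral type is that of $\sum_{q\ge1}\tau^{*q}/q!$, and it is mixing if $\rho_\tau(n)\to0$ \cite{CFS}. It has zero entropy if $\tau$ is singular \cite{dlRe}.

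We say that a system $T$ \emph{carries} a $\tau$-process if there is one of the form $w_s=w_0\circ T^s$. The system $G_\tau$ carries a $\tau'$-process for every symmetric probability $\tau'\ll\tau$: take for $w_0$ the element of the closed span of the coordinates that corresponds to $\sqrt{d\tau'/d\tau}\in L^2(\tau)$.

For finite $\Lambda\subset\Z$, let $\kappa_\tau(\Lambda)$ be the operator norm of the covariance matrix of $(w_s)_{s\in\Lambda}$. It is the maximum of $\int|g|^2d\tau$ over the $g$ with frequencies in $\Lambda$ and $\|g\|_2\le1$. A Riesz product of a classical kind shows that $\kappa_\tau(\Lambda)$ can grow arbitrarily slowly with $|\Lambda|$ while $\tau$ is singular.

\begin{lemma}\label{lem.riesz}
Let $(M_j)_{j\ge1}$ be positive integers. There are mutually equivalent, symmetric, singular probability measures $(\tau_d)_{d\ge1}$, with Fourier coefficients tending to zero, such that $b(\tau_d)\le1/d$ and
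$$\kappa_{\tau_d}(\Lambda)\le2\,(3/2)^j\qquad\text{whenever }|\Lambda|\le M_j.$$
\end{lemma}

\begin{proof}
Choose increasing powers of two $q_k\ge\max(k,M_k)^2$, and positive integers $n_k$ with $n_{k+1}>2\sum_{i\le k}q_in_i$. The Rudin--Shapiro polynomials $R_k=\sum_{a=1}^{q_k}\pm e(a\theta)$ satisfy $|R_k|\le\sqrt{2q_k}$ \cite{Ru}. Put
$$P_k(\theta)=\frac{\operatorname{Re}R_k(n_k\theta)}{2\sqrt{2q_k}}.$$
Then $P_k$ is even, $|P_k|\le1/2$, $\|P_k\|_2^2=1/16$ and $|\hat P_k|\le q_k^{-1/2}$.

An integer has at most one representation as a finite sum $\sum a_kn_k$ with $|a_k|\le q_k$. Hence the product $\prod_{k\ge d}(1+P_k)\,d\theta$ converges weakly to a symmetric probability $\tau_d$. Its coefficient at $\sum_{k\ge d}a_kn_k$ is $\prod_{a_k\ne0}\hat P_k(a_kn_k)$, and its other coefficients vanish. So the coefficients tend to zero, and $b(\tau_d)\le q_d^{-1/2}\le 1/d$. The measures are equivalent because $\tau_d=(1+P_d)\tau_{d+1}$.

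Let $|\Lambda|\le M_j$ and $i=\max(d,j)$. Then $\tau_d\le(3/2)^j\tau_i$ and $\kappa_{\tau_i}(\Lambda)\le1+M_jb(\tau_i)\le2$, which gives the bound.

Finally, the $P_k$ are orthogonal in $L^2(\Leb)$, while $\int P_k\,d\tau_1=1/16$ and $\int P_kP_l\,d\tau_1=1/16^2$ for $k\ne l$. The averages $\frac1n\sum_{k\le n}P_k$ thus tend to $0$ in $L^2(\Leb)$ and to $1/16$ in $L^2(\tau_1)$. Hence $\tau_1$ is singular.
\end{proof}

\subsection{A criterion for infinite Lebesgue multiplicity in a product}

As in \cite{FFK} and \cite[Lemma 2]{AFT}, we detect multiplicity with almost orthogonal cyclic spaces.

\begin{lemma}\label{lem.product}
Let $2<p,q<\infty$ with $1/p+1/q=1/2$. Suppose that for every $\eta>0$ the system $S$ has a unit vector $f\in L^2_0$ with $\sum_{n\ne0}|\rho_f(n)|^p\le\eta^p$, and that $S'$ has a unit vector $f'$ with $\rho_{f'}\in\ell^q$. Then $S\times S'$ has a Lebesgue component of infinite multiplicity.
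\end{lemma}

\begin{proof}
Let $h_a=U_S^af\otimes f'$. We have
$$\langle U_{S\times S'}^nh_a,h_{a'}\rangle=\rho_f(n+a-a')\,\rho_{f'}(n),$$
which is square summable in $n$ by H\"older's inequality. The cross spectral measure of $h_a$ and $h_{a'}$ therefore has a density $D_{a-a'}\in L^2(\Leb)$. The same inequality gives $\|D_0-1\|_2\le\eta\|\rho_{f'}\|_q$. Approximating $\rho_f$ and $\rho_{f'}$ by finitely supported sequences, we also get $\|D_a\|_2\to0$ as $|a|\to\infty$.

Given $k$, choose $L$ with $\sum_{0<|i|<k}\|D_{iL}\|_2\le\eta$. Outside a set of measure at most $\eta^2(1+\|\rho_{f'}\|_q)^2$ we have $|D_0-1|+\sum_{0<|i|<k}|D_{iL}|<1$, so the matrix $(D_{(i-i')L}(\theta))_{1\le i,i'\le k}$ is invertible. This is the Gram matrix of $k$ vectors in the fibre over $\theta$ of the absolutely continuous part of $U_{S\times S'}$. Since $\eta$ and $k$ are arbitrary, almost every fibre has infinite dimension.
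\end{proof}

\subsection{Making a Gaussian process independent of a discrete variable}

We use Talagrand's transportation inequality \cite{Ta}: a probability on $\R^n$ with relative entropy $D$ with respect to the standard Gaussian law can be coupled to that law with mean square Euclidean distance at most $2D$. By a linear change of variables, the bound is $2kD$ for a centered Gaussian law whose covariance has norm at most $k$.

\begin{lemma}\label{lem.forget}
Let $w$ be a $\tau$-process, and let $\cZ$ and $Z$ be discrete random variables, with $\cZ$ independent of $w$. Let $\Lambda\subset\Z$ be a finite set that is a function of $(\cZ,Z)$ and always satisfies $\kappa_\tau(\Lambda)\le k$. On an extension of the probability space there is a $\tau$-process $w'$, independent of $(\cZ,Z)$, such that
$$\E\sum_{s\in\Lambda}|w_s-w'_s|^2\le2kH(Z).$$
\end{lemma}

\begin{proof}
Condition on $\{\cZ=a,Z=z\}$, and let $p$ be the probability of $Z=z$ given $\cZ=a$. The conditional law of $w$ is at most $1/p$ times its unconditional law. So the conditional law of $(w_s)_{s\in\Lambda}$ has relative entropy at most $\log(1/p)$. Couple it to a vector $(w'_s)_{s\in\Lambda}$ having the unconditional law, at cost at most $2k\log(1/p)$. Complete this vector to a $\tau$-process by using the Gaussian conditional law of the other coordinates.

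The law of $w'$ does not depend on $(a,z)$. The average cost is at most $2kH(Z\mid\cZ)\le2kH(Z)$.
\end{proof}

\subsection{Almost invariant partitions of the integers}

The next lemma is a uniform version of the hyperfiniteness of abelian Cayley graphs. Its point is that the size of the cells depends on the number of the translations and not on their lengths.

\begin{lemma}\label{lem.partitions}
Given positive integers $(K_j)_{j\ge1}$, there are integers $(L_j)_{j\ge1}$ with the following property. For all sets $F_j\subset\Z$ with $|F_j|\le K_j+1$, there are random partitions $\cQ_1,\cQ_2,\ldots$ of $\Z$, each refining the next, such that the cells of $\cQ_j$ have at most $L_j$ elements and, for all $t\in\Z$ and $n\in F_j$,
$$\operatorname{Prob}(\text{$t$ and $t+n$ lie in different cells of $\cQ_j$})\le4^{-j}/K_j.$$
\end{lemma}

\begin{proof}
Let $D\subset\Z$ have at most $K$ elements, and let $\eps>0$. The set $B_k$ of sums of at most $k$ elements of $D\cup(-D)$ has at most $(2k+1)^K$ elements. Hence $|B_{k+1}|\le(1+\eps/2)|B_k|$ for some $k$ bounded in terms of $K$ and $\eps$. The set $R=B_k$ satisfies $|R\triangle(R+n)|\le\eps|R|$ for $n\in D$.

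We now use a familiar device. Give the integers independent uniform marks in $[0,1]$, and let $\chi(t)$ be the point of $t+R$ with the least mark. For $n\in D$, the probability that $\chi(t)\ne\chi(t+n)$ is $|R\triangle(R+n)|/|R\cup(R+n)|\le\eps$.

Start with $W_0=\{0\}$ and $p_0=\mathrm{id}$. At stage $j$, apply this construction with new marks to $D=F_j+W_{j-1}-W_{j-1}$ and $\eps=4^{-j}/K_j$, obtaining $R_j$ and $\chi_j$. Put $W_j=W_{j-1}+R_j$ and $p_j=\chi_j\circ p_{j-1}$, and let $\cQ_j$ be the partition into fibres of $p_j$. By induction, $p_j(t)-t\in W_j$, and $|W_j|$ is bounded by a number $L_j$ that depends only on $K_1,\ldots,K_j$. This bounds the cells. For $n\in F_j$ we have $p_{j-1}(t+n)-p_{j-1}(t)\in D$, which gives the probability estimate.
\end{proof}

\subsection{The strategy}

Suppose that $T$ carries a Gaussian process $w$. Along an orbit of an equivalent system $S$ one reads $w$ at times $\vphi(t)$. The clock $\vphi$ may depend on $w$ in an arbitrary measurable way, and may even determine it, so we cannot simply condition on the clock.

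We reveal it instead from large scales to small ones, separately on each cell of a nested family of partitions. Locating a block of length $2^j$ inside a block twice as long takes only $O(j)$ bits. After each such step, Lemma \ref{lem.forget} restores independence at a small cost. Spectral projections of the observed process that have low dimension on the cells can be revealed at the same time. They then turn out to be almost orthogonal to the process, which forces them to be small. Lemmas \ref{lem.riesz} and \ref{lem.partitions} make the total cost summable.

\section{Separating a Gaussian process from a time change}\label{sec.separate}

In this section $(T,X,\mu)$ is any ergodic system that carries a $\tau$-process $w$, and $(S,Y,\nu)$ is Kakutani equivalent to $T$. We write $U=U_S$. We fix an isomorphism $\pi$ from $T_A$ to $S_B$ and put $c=\nu(B)/\mu(A)$. The constants $C$ and $c_0$ below depend only on $\mu(A)$ and $\nu(B)$.

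\subsection{Transporting the process}\label{sec.transport}

We first modify the equivalence so that it respects long pieces of orbit. Fix $d\ge2$. Let $A'\subset A$ be maximal, modulo null sets, among the sets such that $A',T_AA',\ldots,T_A^{d-1}A'$ are disjoint. Its return times under $T_A$ lie in $[d,2d)$, so $\mu(A)/2d\le\mu(A')\le\mu(A)/d$. Put
$$A_d=\bigsqcup_{0\le a<d}T^aA',\qquad B_d=\bigsqcup_{0\le a<d}S^a\pi A',\qquad \pi_d(T^ax)=S^a\pi x\quad(x\in A').$$
Both $T_{A_d}$ and $S_{B_d}$ are towers of height $d$ over $T_{A'}\simeq S_{\pi A'}$. So $\pi_d$ is an isomorphism between them. It multiplies measures by $c$, and $\mu(A_d)\ge\mu(A)/2$.

We define two functions $r$ and $f=f_d$ on $Y$, both vanishing outside $B_d$. For $x\in A_d$, let $r(\pi_dx)$ be the return time of $x$ to $A_d$, and let $f(\pi_dx)=w_0(x)$. By Kac's formula, and since $w_0$ is a standard Gaussian variable,
\begin{equation}\label{eq.norms}
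\int r\,d\nu=c,\qquad \|f\|^2\le c,\qquad\int f^4d\nu\le3c,\qquad \mu(A_d)\|f\|^2\ge c_0>0.
\end{equation}
We have $r=1$ on every level of $B_d$ except the top one, and each level has measure at most $1/d$. Hence, for $\ell\ge1$,
\begin{equation}\label{eq.runs}
\nu\{r>0\text{ and }r\circ S^u\ne1\text{ for some }|u|<\ell\}\le2\ell/d.
\end{equation}

Our probability space is $(X,\mu)$. For a function $h$ on $Y$ and $t\in\Z$, let $h[t]$ be the random variable equal to $h(S^t\pi_dx)$ for $x\in A_d$ and to $0$ elsewhere. Then $\E|h[t]|^p\le c^{-1}\int|h|^pd\nu$ for $p\geq 1$. In particular,
\begin{equation}\label{eq.moments}
\E\,r[t]\le1,\qquad \E f[t]^4\le3,\qquad \E|h[t]|^2\le1\ \text{ if }\|h\|\le\|f\|.
\end{equation}
For random sequences we put $\langle x,y\rangle_N=\frac1N\sum_{0\le t<N}\E\,x_t\overline{y_t}$, with norm $\|\cdot\|_N$, and we identify $h$ with the sequence $(h[t])$. By the ergodic theorem,
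\begin{equation}\label{eq.limit}
\lim_{N\to\infty}\langle h,h'\rangle_N=\mu(A_d)\langle h,h'\rangle\qquad(h,h'\in L^2(Y,\nu)).
\end{equation}
The \emph{clock} is $\vphi(t)=\sum_{0\le u<t}r[u]$. For $t\ge0$ we have
$$f[t]=w_{\vphi(t)}\ \text{ if }r[t]>0,\qquad f[t]=0\ \text{ otherwise},$$
and $\vphi$ is injective on $\{t\geq 0:r[t]>0\}$.

\subsection{The main estimate}

A \emph{$j$-interval} is an interval $[a2^j,(a+1)2^j)$ with $a\in\Z$.

\begin{definition}
Let $2\le m\le J$ and $N=2^J$. A \emph{hierarchy} consists of partitions $\cQ_m,\ldots,\cQ_J$ of $[0,N)$, each refining the next, and of a subspace $V_Q\subset\mathbb C^Q$ for each cell $Q$. Cells of different levels are regarded as distinct. For $Q\in\cQ_j$, let $n(Q)$ be the number of $j$-intervals that meet $Q$. We put
$$\gamma_j=\frac1N\sum_{Q\in\cQ_j}\bigl(n(Q)+\dim V_Q\bigr),$$
so that $\gamma_j\ge2^{-j}$. We denote by $k_j\ge1$ any upper bound for $\kappa_\tau(\Lambda)$ over the unions $\Lambda$ of at most $\max_{Q\in\cQ_j}n(Q)$ intervals of length $j^22^j$.
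\end{definition}

\begin{proposition}\label{prop.separate}
Given a hierarchy, let
$$\cE=\Bigl(\frac1m+\frac{2^m}d\Bigr)^{1/4}+\sum_{j=m}^J\sqrt{j\,k_j\gamma_j}.$$
\begin{itemize}
\item[(a)] For $n\ne0$, summing over the $t$ such that $t$ and $t+n$ lie in a common cell of $\cQ_m$, we have
$$\Bigl|\frac1N\sum_t\E\,f[t]f[t+n]\Bigr|\le b(\tau)+C\cE.$$
\item[(b)] Let $E_m,\ldots,E_J\subset\T$ be disjoint Borel sets, $v_j=1_{E_j}(U)f$ and $v=\sum v_j$. Then
$$|\langle f,v\rangle_N|\le\sum_{j=m}^J\Delta_j+C\cE,\quad\text{where}\quad\Delta_j^2=\frac1N\sum_{Q\in\cQ_j}\E\dist\bigl((v_j[t])_{t\in Q},V_Q\bigr)^2.$$
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.separate}}

We prove both parts together, taking the $E_j$ empty for (a).

\medskip
\noindent{\bf Step 1. Describing the clock.}
We consider the $j$-intervals $I\subset[0,N)$ with $m\le j\le J$, and write $\vphi(I)=\vphi(\min I)$. Call $I$ \emph{long} if $\sum_{u\in I}r[u]>j^22^j$. By \eqref{eq.moments}, this has probability at most $j^{-2}$. Call $I$ \emph{bad} if it is contained in a long interval (possibly $I$ itself), or if $j=m$ and $r[u]\neq1$ for some $u\in I$.

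Put $z(I)=*$ if $I$ is bad. Otherwise put $z(I)=\vphi(I)-\vphi(I^+)$, where $I^+$ is the $(j+1)$-interval containing $I$; for $j=J$ this means $z(I)=0$. The variable $z(I)$ takes at most $(j+1)^22^{j+1}+2$ values, so
\begin{equation}\label{eq.clock}
H(z(I))\le Cj.
\end{equation}
If $I$ is not bad, the values of $z$ on $I$ and on the intervals above it determine $\vphi(I)$.

Call $t\in[0,N)$ \emph{regular} if its $m$-interval is not bad. If $t$ is regular and $I$ is its $j$-interval, then
\begin{equation}\label{eq.window}
\vphi(t)\in\vphi(I)+[0,j^22^j),\qquad\text{and}\qquad\vphi(t)=\vphi(I)+t-\min I\ \text{ if }j=m.
\end{equation}
Let $x^{J+1}_t=w_{\vphi(t)}$ for regular $t$, and $x^{J+1}_t=0$ otherwise. By \eqref{eq.runs}, the probability that $r[t]>0$ and $t$ is not regular is at most $\sum_{j\ge m}j^{-2}+2^{m+1}/(cd)$. The fourth moment bound in \eqref{eq.moments} and the Cauchy--Schwarz inequality give
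\begin{equation}\label{eq.truncate}
\|f-x^{J+1}\|_N\le C\Bigl(\frac1m+\frac{2^m}d\Bigr)^{1/4}.
\end{equation}

\medskip
\noindent{\bf Step 2. Describing the spectral projections.}
For $Q\in\cQ_j$, project $(v_j[t])_{t\in Q}$ onto $V_Q$. In a fixed orthonormal basis of $V_Q$, round the real and imaginary parts of its coordinates to the nearest integers. Doing this on every cell gives a random sequence $\tilde v_j$ with
\begin{equation}\label{eq.round}
\|v_j-\tilde v_j\|_N\le\Delta_j+\sqrt{\gamma_j}.
\end{equation}
At level $j$ there are at most $2\gamma_jN$ rounded integers. Rounding at most doubles the modulus, so by \eqref{eq.moments} their second moments add up to at most $4N$. For an integer valued variable $\xi$, comparison with the law proportional to $\exp(-n^2/2^j)$ gives
$$H(\xi)\le\log(3\cdot2^{j/2})+2^{-j}\E\,\xi^2.$$

Let the \emph{label} $Z_Q$ consist of the rounded integers of $Q$ and of the $z(I)$ for the $j$-intervals $I$ that meet $Q$. From the last inequality, \eqref{eq.clock} and $\gamma_j\ge2^{-j}$ we get
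\begin{equation}\label{eq.entropy}
\sum_{Q\in\cQ_j}H(Z_Q)\le Cj\gamma_jN.
\end{equation}

\medskip
\noindent{\bf Step 3. Resampling.}
For $Q\in\cQ_j$, let $\cZ_Q$ be the list of the labels of $Q$ and of the cells of higher levels that contain it. Let $\Lambda_Q$ be the union of the sets $\vphi(I)+[0,j^22^j)$ over the $j$-intervals $I$ that meet $Q$ and are not bad. If $I$ meets $Q$, then at each higher level the interval above $I$ meets the cell above $Q$. Hence $\Lambda_Q$ is a function of $\cZ_Q$. Also $\kappa_\tau(\Lambda_Q)\le k_j$.

We construct a $\tau$-process $w^Q$ independent of $\cZ_Q$ for every cell, by descending induction on the level. For $j<J$ let $Q^+$ be the cell of level $j+1$ containing $Q$. For $j=J$ we agree that $w^{Q^+}=w$ and that $\cZ_{Q^+}$ is constant. Lemma \ref{lem.forget}, applied to $w^{Q^+}$, $\cZ_{Q^+}$, $Z_Q$ and $\Lambda_Q$, gives $w^Q$ with
$$\E\sum_{s\in\Lambda_Q}|w^Q_s-w^{Q^+}_s|^2\le2k_jH(Z_Q).$$

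For $t\in Q\in\cQ_j$, put $x^j_t=w^Q_{\vphi(t)}$ if $t$ is regular, and $x^j_t=0$ otherwise. The clock and the labels are always those of the original point of $X$. By \eqref{eq.window}, the numbers $\vphi(t)$ for regular $t\in Q$ are distinct elements of $\Lambda_Q$. So \eqref{eq.entropy} gives $\|x^j-x^{j+1}\|_N^2\le Cjk_j\gamma_j$. Together with \eqref{eq.truncate}, this yields
\begin{equation}\label{eq.close}
\|f-x^m\|_N\le C\cE.
\end{equation}

\medskip
\noindent{\bf Step 4. Using the independence.}
Let $t\in Q\in\cQ_m$. The list $\cZ_Q$ determines whether $t$ is regular, the value of $\vphi(t)$ if it is, and all the values $\tilde v_j(t)$. Since $w^Q$ is independent of $\cZ_Q$, we get
$$\E|x^m_t|^2\le1,\qquad\E\,x^m_t\,\overline{\tilde v_j(t)}=0,\qquad|\E\,x^m_tx^m_{t'}|\le b(\tau)\quad(t'\in Q,\ t'\ne t).$$
Replacing $f$ by $x^m$ changes the average in (a) by at most $2\|f-x^m\|_N$, so (a) follows from \eqref{eq.close}. For (b), we have
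$$\langle f,v\rangle_N=\langle f-x^m,v\rangle_N+\sum_{j=m}^J\langle x^m,v_j-\tilde v_j\rangle_N.$$
Since $\|v\|_N\le1$ and $\|x^m\|_N\le1$, we conclude by \eqref{eq.close} and \eqref{eq.round}. \hfill$\Box$

\section{A class with almost square summable correlations}

\subsection{Thin sets}

We first show that the spectral measure of $f_d$ gives little mass to small sets defined by few frequencies, however large those frequencies are.

\begin{definition}
Let $(K_j)_{j\ge1}$ be positive integers. A set $E\subset\T$ is \emph{$m$-thin} if $E=\bigcup_{j\ge m}\{|g_j|\ge1\}$, where $g_j$ is a trigonometric polynomial with at most $K_j$ frequencies, $\|g_j\|_2\le4^{-j}$, and all but finitely many $g_j$ vanish.
\end{definition}

An $(m+1)$-thin set is also $m$-thin.

\begin{proposition}\label{prop.thin}
For every sequence $(K_j)$ there is a mixing Gaussian system $T$ of zero entropy with the following property. Let $(S,Y,\nu)$ be Kakutani equivalent to $T$ and let $\delta>0$. There is $m$ such that, for every $\eps>0$, some unit vector of $L^2(Y,\nu)$ has a spectral measure $\sigma$ with
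$$b(\sigma)\le\eps,\qquad\sigma(E)\le\delta\ \text{ for every $m$-thin set }E.$$
\end{proposition}

\subsection{Proof of Theorem \ref{main.almost}}

We deduce the theorem from the proposition by duality. Decreasing $\Omega$ if necessary, we assume that $\Omega(K)\le1+\log K$.

Consider the real trigonometric polynomials $h$ with $\hat h(0)=0$ such that, for some $K\ge1$, $h$ has at most $2K$ frequencies and $\|h\|_2\le\Omega(K)^{-1/2}$. Let $\cG$ be their convex hull. For finite nonempty $F\subset\Z\setminus\{0\}$, the number $(\sum_{n\in F}|\rho_f(n)|^2)^{1/2}$ equals $\int\operatorname{Re}p\,d\sigma_f$ for some $p$ with frequencies in $F$ and $\|p\|_2=1$. Moreover $\Omega(|F|)^{-1/2}\operatorname{Re}p\in\cG$. So \eqref{eq.main} holds as soon as
\begin{equation}\label{eq.dual}
\int g\,d\sigma_f\le\sqrt\eta\qquad\text{for all }g\in\cG.
\end{equation}

Order the terms of a polynomial $g$ by decreasing modulus, and let $g^{[K']}$ be the sum of the first $K'$ of them. This is a best $L^2$ approximation of $g$ with $K'$ frequencies. For $g\in\cG$ and any $K$, splitting the convex combination gives $g=g'+g''$ with $\sum|\hat g'(n)|\le\sqrt{2K}$ and $\|g''\|_2\le\Omega(K)^{-1/2}$. Therefore
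$$\|g-g^{[K']}\|_2\le\|g-(g')^{[K']}\|_2\le\sqrt{2K/K'}+\Omega(K)^{-1/2}.$$
Since $\Omega$ is unbounded, there is an increasing sequence $(K_j)$, depending only on $\Omega$, such that $\|g-g^{[K_j]}\|_2\le8^{-j-1}$ for all $g\in\cG$. Let $T$ be given by Proposition \ref{prop.thin} for this sequence.

Let $S$ and $\eta$ be given, and put $\delta=\min(1/2,\eta/36)$. Take $m$ as in the proposition, and increase it so that $2^{-m}\le\delta$. Let $f_0$ be the unit vector given for $\eps=\delta/K_m$, and let $\sigma$ be its spectral measure.

Fix $g\in\cG$. Put $g_*=g^{[K_m]}$ and $g_j=2^j(g^{[K_j]}-g^{[K_{j-1}]})$ for $j>m$. Then $\|g_j\|_2\le4^{-j}$, so $E=\bigcup_{j>m}\{|g_j|\ge1\}$ is $m$-thin and $\sigma(E)\le\delta$. Outside $E$ we have $|g-g_*|\le2^{-m}\le\delta$. Since $\hat g_*(0)=0$ and $\|g_*\|_2\le1$,
$$\Bigl|\int g_*\,d\sigma\Bigr|\le\eps\sqrt{K_m}\le\delta,\qquad\int|g_*|^2d\sigma\le1+\eps K_m\le2.$$
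It follows that $|\int_{\T\setminus E}g\,d\sigma|\le2\delta+\sqrt{2\delta}\le3\sqrt\delta$. Thus $a=1_{\T\setminus E}/\sigma(\T\setminus E)$ satisfies $\int ga\,d\sigma\le6\sqrt\delta\le\sqrt\eta$, and it belongs to
$$\mathcal A=\Bigl\{a\in L^\infty(\sigma):0\le a\le2,\ \int a\,d\sigma=1\Bigr\}.$$

The set $\mathcal A$ is convex and weak-$*$ compact, $\cG$ is convex, and $\int ga\,d\sigma$ is bilinear and separately continuous. By the minimax theorem \cite{Si}, a single $a\in\mathcal A$ satisfies $\int ga\,d\sigma\le\sqrt\eta$ for all $g\in\cG$. The unit vector $f=\sqrt a\,(U_S)f_0$ has spectral measure $a\sigma$, so it satisfies \eqref{eq.dual} and hence \eqref{eq.main}. As $\Omega(K)=o(K)$, Wiener's lemma shows that $\sigma_f$ has no atom. In particular $f$ has mean zero. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop.thin}}

Take $(L_j)$ from Lemma \ref{lem.partitions}, and then $(\tau_d)$ from Lemma \ref{lem.riesz} with $M_j=L_jj^22^j$. The system $T=G_{\tau_1}$ is mixing and has zero entropy. For each $d\geq 2$ it carries a $\tau_d$-process, and we define $f=f_d$ from this process as in \S\ref{sec.transport}.

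We use the partitions of Lemma \ref{lem.partitions} of levels $m,\ldots,J$, restricted to $[0,N)$. We apply Proposition \ref{prop.separate} to each realization of these partitions, and then average over them. Since $n(Q)\le L_j$, we can always take $k_j=2(3/2)^j$.

In both steps below, $1\in F_j$ and $\dim V_Q\le4^{-j}|Q|$. The number of cells that meet a $j$-interval is at most one plus the number of pairs $t,t+1$ in it that are separated. So the average of $\gamma_j$ is at most $2^{-j}+2\cdot4^{-j}\le2\cdot2^{-j}$. By concavity, the average of $\cE$ is at most
$$\omega(m,d)=\Bigl(\frac1m+\frac{2^m}d\Bigr)^{1/4}+2\sum_{j\ge m}\sqrt{j\,(3/4)^j}.$$
Note that $\lim_{m\to\infty}\lim_{d\to\infty}\omega(m,d)=0$.

\medskip
\noindent{\bf Step 1. The correlations are uniformly small.}
Let $n\ne0$. Take $F_j=\{1,n\}$ and $V_Q=\{0\}$. On average, the proportion of $t\in[0,N)$ omitted in Proposition \ref{prop.separate}(a) is at most $4^{-m}+|n|/N$, and each omitted term has modulus at most $1$. Letting $J\to\infty$ and using \eqref{eq.limit}, we get
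$$\mu(A_d)|\rho_{f_d}(n)|\le1/d+4^{-m}+C\omega(m,d).$$
This holds for all $n\neq0$ and $m\ge2$. By \eqref{eq.norms}, the probability measures $\sigma^{(d)}=\sigma_{f_d}/\|f_d\|^2$ therefore satisfy $b(\sigma^{(d)})\to0$ as $d\to\infty$.

\medskip
\noindent{\bf Step 2. Thin sets have small measure.}
Let $E$ be $m$-thin, with polynomials $g_j$. Write it as a disjoint union of Borel sets $E_j\subset\{|g_j|\ge1\}$, and take $J$ so large that $g_j=0$ for $j>J$. Let $F_j$ consist of $1$ and the frequencies of $g_j$.

For $Q\in\cQ_j$, the matrix $\Gamma_Q=(\hat g_j(s-t))_{t,s\in Q}$ has squared Hilbert--Schmidt norm at most $16^{-j}|Q|$. Let $V_Q$ be spanned by its left singular vectors with singular values larger than $2^{-j}$. Then
$$\dim V_Q\le4^{-j}|Q|,\qquad\dist(\Gamma_Qu,V_Q)\le2^{-j}|u|\quad(u\in\mathbb C^Q).$$

If $g_j=0$, then $v_j=0$ and $\Delta_j=0$. For the finitely many other $j$, put $u_j=(1_{E_j}/g_j)(U)f$. Then $\|u_j\|\le\|f\|$ and $v_j=g_j(U)u_j$. So for $t\in Q$, the difference between $v_j[t]$ and the $t$-th coordinate of $\Gamma_Q(u_j[s])_{s\in Q}$ is
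$$\sum_{n:\ t+n\notin Q}\hat g_j(n)\,u_j[t+n].$$
By Cauchy--Schwarz and \eqref{eq.moments}, its second moment is at most the number of frequencies $n$ of $g_j$ with $t+n\notin Q$. Averaged over $t$ and over the partitions, this number is at most $4^{-j}+o(1)$ as $J\to\infty$. Hence the average of $\Delta_j$ is at most $2\cdot2^{-j}+o(1)$.

Since $\langle f,v\rangle=\sigma_f(E)$, Proposition \ref{prop.separate}(b) and \eqref{eq.limit} give
$$c_0\,\sigma^{(d)}(E)\le\mu(A_d)\,\sigma_{f_d}(E)\le4\cdot2^{-m}+C\omega(m,d).$$
Given $\delta$, we fix $m$ such that the right side is at most $c_0\delta$ for all large $d$. Given $\eps$, we then take $d$ so large that also $b(\sigma^{(d)})\le\eps$. The vector $f_d/\|f_d\|$ has the required properties. \hfill$\Box$

\medskip
The proof used only that $T$ is ergodic and carries the $\tau_d$-processes. The conclusion \eqref{eq.main} therefore holds in the class of every ergodic extension of $G_{\tau_1}$, for instance $R\times G_{\tau_1}$ with $R$ an arbitrary ergodic system.

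\section{Proofs of Theorems \ref{main.product}, \ref{main.least} and \ref{main.dim}}

\subsection{Proof of Theorem \ref{main.product}}

Apply Theorem \ref{main.almost} with $\Omega(K)=1+\log K$. By \eqref{eq.main}, the $K$-th largest of the numbers $|\rho_f(n)|^2$, $n\ne0$, is at most $\eta(1+\log K)/K$. Hence $\sum_{n\ne0}|\rho_f(n)|^p\le C_p\,\eta^{p/2}$ for every $p>2$. This applies to both $S$ and $S'$, and Lemma \ref{lem.product} with $p=q=4$ gives the result. \hfill$\Box$

\medskip
The same argument allows $S'$ to be any system with a nonzero function whose correlations are in $\ell^q$ for some finite $q$.

\subsection{Proof of Theorem \ref{main.least}}

Choose a compact set $Z$ with $\sigma(Z)=0<\Leb(Z)$. The continuous functions $\max(0,1-n\dist(\cdot,Z))$ decrease to $1_Z$. Approximating some of them uniformly, we get trigonometric polynomials $p_k$, $k\geq1$, that converge to $1_Z$ boundedly and at every point, with $\|p_k-1_Z\|_2\le4^{-k}$. Put $p_0=0$ and $h_k=p_k-p_{k-1}$, so that $\|h_k\|_2\le5\cdot4^{-k}$.

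Choose integers $0=N_0<N_1<\cdots$ such that $h_k$ has at most $N_k$ frequencies, and let $\Omega(K)=4^k$ for $N_{k-1}<K\le N_k$. Let $T$ be given by Theorem \ref{main.almost}. For $S$ in its class and $f$ as in \eqref{eq.main}, the Cauchy--Schwarz inequality gives
$$|\sigma_f(Z)-\Leb(Z)|\le\sum_{k\ge1}\Bigl|\sum_{n\ne0}\hat h_k(n)\rho_f(n)\Bigr|\le\sum_{k\ge1}5\cdot4^{-k}\,2^k\sqrt\eta=5\sqrt\eta.$$
For small $\eta$ we get $\sigma_f(Z)>0$, so $\sigma_S\not\ll\sigma$. The last assertion of the theorem follows, since the Lebesgue type can always be induced \cite{dlRa}. \hfill$\Box$

\subsection{Proof of Theorem \ref{main.dim}}

Here the constants may also depend on $\tau$ and on the exponents chosen below.

\medskip
\noindent{\bf Step 1. The lower bound.}
Suppose that $\dim\sigma_S<\beta<\alpha<\dim\tau$. The number $\dim\tau$ is the essential supremum of the lower local dimension of $\tau$ \cite[Chapter 10]{Fa}. So the normalized restriction $\tau'$ of $\tau$ to a suitable symmetric set satisfies $\tau'(I)\le C|I|^\alpha$ for all arcs $I$. We apply Section \ref{sec.separate} to a $\tau'$-process carried by $G_\tau$.

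Let $g$ have frequencies in $[0,L)$. On an arc $I$ of length $1/L$ we have $\sup_I|g|^2\le L\int_I|g|^2+2\int_I|gg'|$. Summing over $L$ such arcs and using $\|g'\|_2\le2\pi L\|g\|_2$, we get $\int|g|^2d\tau'\le CL^{1-\alpha}\|g\|_2^2$. We take for $\cQ_j$ the partition into $j$-intervals. Then $n(Q)=1$, and we can take $k_j=Cj^22^{(1-\alpha)j}$.

Choose $\eps>0$ with $\beta'=\beta(1+\eps)<\alpha$. Let $Z$ be a Borel set of dimension less than $\beta$ that carries $\sigma_S$ and contains $0$. It carries the spectral measure of $f=f_d$. Given $m\geq 2$, cover $Z$ by countably many arcs $I$ of positive length at most $2^{-(1+\eps)m}$, with $\sum|I|^\beta\le1$. For $j\ge m$, let $I_{j,i}$ be those arcs whose length lies in $(2^{-(1+\eps)(j+1)},2^{-(1+\eps)j}]$. There are at most $2^{\beta'(j+1)}$ of them. Choose points $\theta_{j,i}\in I_{j,i}$ and disjoint Borel sets $E_{j,i}\subset I_{j,i}$ that cover $Z$, and put $E_j=\bigcup_iE_{j,i}$.

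For $Q=[t_0,t_0+2^j)$, let $V_Q$ be spanned by the sequences $t\mapsto e(t\theta_{j,i})$. Then $\gamma_j\le3\cdot2^{(\beta'-1)j}$. Put $v_{j,i}=1_{E_{j,i}}(U)f$. For $0\le a<2^j$,
$$v_j[t_0+a]-\sum_ie(a\theta_{j,i})\,v_{j,i}[t_0]=h_a[t_0],\quad\text{where}\quad h_a=\sum_i\bigl(U^a-e(a\theta_{j,i})\bigr)v_{j,i}.$$
The spectral theorem gives $\|h_a\|\le2\pi2^{-\eps j}\|f\|$. So $\Delta_j\le2\pi2^{-\eps j}$ by \eqref{eq.moments}.

Apply Proposition \ref{prop.separate}(b) to the sets $E_j$ with $j\le J_0$, taking the others empty. Letting $J\to\infty$ and then $J_0\to\infty$, we obtain
$$c_0\le\mu(A_d)\|f\|^2\le C\Bigl(\frac1m+\frac{2^m}d\Bigr)^{1/4}+C\sum_{j\ge m}\bigl(2^{-\eps j}+j^{3/2}2^{-(\alpha-\beta')j/2}\bigr).$$
This is false if we choose $m$ large and then $d$ large.

\medskip
\noindent{\bf Step 2. The examples.}
For $\alpha=0$ take the class of an irrational rotation. For $0<\alpha\le1$ we use a standard construction with restricted digits. Let $D\subset\N$ be the union of the blocks $(k^2,k^2+\lfloor2\alpha k\rfloor]$, $k\ge1$. It contains no square, and $|D\cap[1,n]|=\alpha n+O(\sqrt n)$.

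Let $\tau$ be the law of $\pm\sum_{i\in D}\xi_i2^{-i}$ modulo $1$, where the sign and the digits $\xi_i\in\{0,1\}$ are independent and uniform. It is singular because infinitely many digits are forced to vanish, so $G_\tau$ has zero entropy. Arcs of length $2^{-n}$ have $\tau$-measure at most $2^{-\alpha n+O(\sqrt n)}$. Hence $\tau$ is continuous and $\dim\tau\ge\alpha$.

The measure $\tau^{*q}$ is carried by the sums $\sum_{i\in D}a_i2^{-i}$ with integers $|a_i|\le q$. The contribution of the $k$-th block takes at most $3q\,2^{2\alpha k}$ values, and the blocks with $k\ge n$ together contribute at most $q2^{-n^2}$ in modulus. So these sums are covered by at most $(3q)^n2^{\alpha n^2}$ arcs of length $2q2^{-n^2}$, and they form a set of dimension at most $\alpha$. Taking the union over $q$, we get $\dim\sigma_{G_\tau}\le\alpha$. By Step 1, the minimum of $\dim\sigma_S$ on the class of $G_\tau$ is $\alpha$. \hfill$\Box$

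\end{document}
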